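\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmp}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Hil}{\mathsf{Hil}}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}

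\begin{document}
\title[Salberger's device in bounded degree]{Salberger's device in bounded degree and closed points on fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{zero-cycles, weak approximation, Brauer--Manin obstruction, symmetric powers}

\begin{abstract}
Let $X\to\PP^1$ be a fibration in rationally connected varieties over a number field, whose non-split fibres lie over points of degree at most $\delta$. For every $d\ge 2\delta-1$, we prove that the Brauer--Manin obstruction is the only one to weak approximation by closed points of degree $d$ on $X$, provided it is the only one for rational points on the fibres over the points of degree $d$ of a generalized Hilbertian subset. The bound depends neither on the number of non-split fibres nor on their splitting fields. We give versions over curves of any genus and over projective space.
\end{abstract}

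\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth, projective, geometrically integral variety over a number field $k$. The conjecture $(E)$ of Colliot-Th\'el\`ene, Sansuc, Kato and Saito predicts that local zero-cycles orthogonal to $\Br(X)$ can be approximated in the Chow groups by a global zero-cycle. It says nothing about the degrees of the closed points that are needed. For $d\ge1$, we consider the following finer property.

\smallskip
$(W_d)$ Every family $\{z_v\}$ of effective local zero-cycles of degree $d$ that is orthogonal to $\Br(X)$ can be approximated, at any finite set of places and in the topology of $(\Sym^dX)(k_v)$, by a single closed point of degree $d$.
\smallskip

Property $(W_1)$ says that the rational points are dense in the Brauer--Manin set. Colliot-Th\'el\`ene conjectures that it holds for rationally connected varieties.

Suppose that we are given a fibration $\pi:X\to B$ and a generalized Hilbertian subset $\Hil\subset B$ (see \S\ref{conv}). Our arithmetic hypothesis is:

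\smallskip
$(F_d)$ For every $\theta\in\Hil$ of degree $d$, the $k(\theta)$-variety $X_\theta$ satisfies $(W_1)$.
\smallskip

Earlier work goes in two directions.

\noindent-- \emph{Arbitrary degenerate locus, large degree.} Salberger's device \cite{Sal} was developed in \cite{CTSD,CTSkSD,Wit}. Liang \cite{Liang} obtained the Hasse principle and approximation in the Chow groups, with Brauer--Manin obstruction, over $\PP^n$ and over curves whose Jacobian has finite Tate--Shafarevich group. He assumed that the degenerate fibres are split by abelian extensions, and that the fibres over $\Hil$ satisfy the Hasse principle or weak approximation. Harpaz and Wittenberg \cite{HW} removed the first assumption and allowed a Brauer--Manin obstruction in rationally connected fibres. These arguments interpolate prescribed values at all the degenerate points. Over $\PP^1$, they need closed points of degree at least about $r$, the total degree of the non-split locus. For conic bundles, the effectivity theorem of \cite{CTC} applies from about degree $r/2$.

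\noindent-- \emph{Degree one, special degenerate locus.} Over $\PP^1$, with rationally connected fibres, $(F_1)$ implies $(W_1)$ if $r\le2$ \cite{HWW}, or if $k=\Q$ and all non-split fibres lie over rational points \cite{HW,BM,Mat}. Kai \cite{Kai} extended to all number fields the earlier theorem of \cite{HSW}, which concerns rational degenerate points, abelian splitting fields and fibres without obstruction.

We keep an arbitrary degenerate locus and remove the dependence on the number of its components. For $B$ a curve or $\PP^n$, let $\Delta=\Delta(\pi)$ be the largest total degree of a set of \emph{at most two} codimension $1$ points of $B$ with non-split fibre, and put
\[
d_0=\max(1,\Delta-1).
\]
If all these points have degree at most $\delta\ge1$, then $d_0\le2\delta-1$. When $B$ is a curve and $\cL$ is a very ample line bundle of degree $d$ on it, let $Y_\cL$ be the variety of effective zero-cycles $z$ on $X$ such that $\pi_*z$ is a reduced member of $|\cL|$ over which $\pi$ is smooth. For $B=\PP^1$ it is a dense open subset of $\Sym^dX$.

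\begin{thmp}
Let $\pi:X\to B$ be a fibration over a number field, with rationally connected generic fibre.
\begin{enumerate}
\item If $B=\PP^1$ and $d\ge d_0$, then $(F_d)$ implies that $X$ satisfies $(W_d)$.
\item Let $B$ be a curve of genus $g$ and let $\cL$ have degree $d\ge2g+d_0$. Assume $(F_d)$. Then every point of $\prod_vY_\cL(k_v)$ orthogonal to $\Br_{\rm nr}(Y_\cL)$ can be approximated by a closed point $x\in X$ of degree $d$ with $\pi_*x\in|\cL|$.
\item Let $B=\PP^n$, $d\ge d_0$ and $e\ge1$. Assume $(F_{de})$. For every family $\{z_v\}$ of effective zero-cycles of degree $e$ orthogonal to $\Br(X)$, the family $\{dz_v\}$ can be approximated by a closed point of degree $de$.
\end{enumerate}
\end{thmp}

Compared with \cite{Liang,HW}, the hypothesis bears on the fibres of one degree only, the approximation is $v$-adic, and the degree is bounded in terms of two degenerate points. Remark \ref{general} treats fibres that are not rationally connected. For $B=\PP^1$, part (2) gives Colliot-Th\'el\`ene's conjecture for the smooth projective models of $\Sym^dX$. Chen and Zhang \cite{CZ} obtained this conclusion when $X$ itself satisfies the conjecture over suitable finite extensions of $k$; see also \cite{LLZ}.

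As an example, take a conic bundle $y^2-az^2=q_1(t)\cdots q_s(t)$ with the $q_i$ quadratic. If its Brauer--Manin set is nonempty, it has a closed point of degree $3$, however large $s$ is.

One would like (1) for all $d\ge1$. We do not prove it for $d<d_0$. For $d=1$ and arbitrary $\Delta$ it is the open fibration problem for rational points \cite[Question 1.2]{HWW}.

In \S\ref{curve} we reduce (1) and (2) to a statement on values of linear maps, following the methods of \cite{Har,HW,HWW}. We prove that statement in \S\ref{device}. It replaces interpolation by a theorem on primes in several different number fields, each prime being a norm from a prescribed extension. The main input is a Gowers norm estimate from Kai's preprint \cite{Kai}. Part (3) is proved in \S\ref{proj}, and \S\ref{examples} gives unconditional applications.

\section{Conventions and recollections}\label{conv}

\textbf{Conventions.} A \emph{fibration} is a dominant morphism of smooth, projective, geometrically integral varieties with geometrically integral generic fibre. A fibre is \emph{split} if it has a geometrically integral open subscheme. Rational connectedness is meant geometrically. We use two consequences of \cite{GHS} for a fibration with rationally connected generic fibre. If the base is a curve, every fibre has a component of multiplicity one. If the base is rationally connected, so is the total space. Finite sets $S$ of places always contain the archimedean ones.

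\smallskip
\textbf{Generalized Hilbertian subsets and thin sets.} A finite \'etale cover $U'\to U$ of a dense open subset of $B$, with $U'$ integral, defines a \emph{generalized Hilbertian subset}: the set of closed points of $U$ with connected preimage. The intersection of two such sets contains a third. We always take $\pi$ smooth over $U$.

If $U$ is open in a $k$-vector space $V$, the rational points with disconnected preimage form a thin set. Put $D=\dim_\Q V$. A thin subset of $V$ has
\begin{equation}\label{thin}
O(H^{D-1/2}\log H)
\end{equation}
points of size at most $H$ in a fixed lattice \cite[\S\S9.2, 13.1]{Ser}.

\smallskip
\textbf{The formal lemma} \cite[Cor.~2.6.1]{Har}. Let $Y$ be smooth and geometrically integral, let $\cB\subset\Br(Y)$ be a finite subgroup, and let $\{y_v\}\in\prod_vY(k_v)$ be orthogonal to $\cB\cap\Br_{\rm nr}(Y)$. For every finite $S$ there are a finite set $S'\supset S$ and points $y'_v\in Y(k_v)$ for $v\in S'$, equal to $y_v$ for $v\in S$, such that $\sum_{v\in S'}\inv_v\beta(y_v')=0$ for all $\beta\in\cB$.

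\smallskip
\textbf{Specialization of the Brauer group} \cite[Prop.~4.1]{HW}. Suppose that $B$ is a curve and that the generic fibre $X_\eta$ is rationally connected. There is a finite subgroup $\cA\subset\Br(X_\eta)$ that specializes onto $\Br(X_\theta)/\Br(k(\theta))$ for all $\theta$ in some generalized Hilbertian subset.

\smallskip
\textbf{Independent maps.} We call a finite family of linear maps $\psi_i:V\to V_i$ \emph{independent} if each $\psi_i$ is onto and $(\psi_i,\psi_j):V\to V_i\times V_j$ is onto for $i\ne j$. Then $\psi_i(\ker\psi_j)=V_i$ and $\ker\psi_i+\ker\psi_j=V$. For maps of lattices, the condition is imposed after tensoring with $\Q$; it then holds modulo all large primes.

\section{The case where the base is a curve}\label{curve}

Let $\pi:X\to C$ be a fibration over a curve of genus $g$, each of whose fibres has a component of multiplicity one. Let $\cA\subset\Br(X_\eta)$ be a finite subgroup, and let $\cL$ be a line bundle of degree $d\ge2g+d_0$. Choose a dense open $C^0\subset C$ over which $\pi$ is smooth and the classes in $\cA$ are defined.

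\begin{prop}\label{key}
Let $\{z_v\}$ be one of the following:
\begin{enumerate}
\item[(a)] for $C=\PP^1$, a family of effective zero-cycles of degree $d$ orthogonal to $\Br(X)$;
\item[(b)] a point of $\prod_vY_\cL(k_v)$ orthogonal to $\Br_{\rm nr}(Y_\cL)$.
\end{enumerate}
For every finite $S$ there are a closed point $\theta\in\Hil\cap C^0$ belonging to $|\cL|$ and an adelic point $\{x_w\}$ of $X_\theta$ orthogonal to $\cA$, such that $\sum_{w\mid v}x_w$ is arbitrarily close to $z_v$ for $v\in S$.
\end{prop}

\begin{proof}[Proof of parts (1) and (2) of the Main Theorem]
Take $\cA$ as in \S\ref{conv} and shrink $\Hil$ accordingly. The adelic point given by the proposition is then orthogonal to $\Br(X_\theta)$. By $(F_d)$ it can be approximated by a $k(\theta)$-point of $X_\theta$. This is the required closed point of $X$.
\end{proof}

The next statement plays the role of Salberger's device. It is proved in \S\ref{device}.

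\begin{prop}\label{split}
Let $V$ be a $k$-vector space of finite dimension at least $2$, with an $O_k$-lattice $\cV$. Let $k_i/k$ be finitely many finite extensions, $L_i/k_i$ finite Galois extensions, and $\psi_i:V\to k_i$ independent $k$-linear maps. The following holds for every sufficiently large finite $S$.

Let $P_v\in V\otimes k_v$ be given for $v\in S$, with all $\psi_i(P_v)$ invertible. Assume that for every $i$ and every character $\chi:\Gal(L_i/k_i)\to\Q/\Z$,
\begin{equation}\label{recip}
\sum_{v\in S}\inv_v\cores_{k_i/k}(\chi,\psi_i(P_v))=0.
\end{equation}
Then there is $P\in V$, outside any given thin set, such that:
\begin{enumerate}
\item[(i)] $P$ is arbitrarily close to $P_v$ at the finite $v\in S$, and for some real $\lambda>0$ so is $P/\lambda$ at the archimedean $v$;
\item[(ii)] for $v\notin S$, the vector $P$ lies in $\cV\otimes O_v$ and is nonzero modulo $v$;
\item[(iii)] every place of $k_i$ outside $S$ that divides $\psi_i(P)$ splits completely in $L_i$.
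\end{enumerate}
\end{prop}

We fix some notation. Write $C\setminus C^0=M\sqcup M'$, where $M$ consists of the points with non-split fibre. Put $V=H^0(C,\cL)$. For $m\in M\cup M'$, let $k_m$ be the residue field. A trivialization of $\cL$ at $m$ gives an evaluation map $\psi_m:V\to k_m$. As $d\ge2g+1$, the bundle $\cL$ is very ample. As $d-\Delta\ge2g-1$, Riemann--Roch shows that \emph{the family $(\psi_m)_{m\in M}$ is independent}. No independence will be needed for $M'$.

For each $m$, choose a smooth irreducible open subscheme $E_m\subset X_m$, geometrically irreducible over $k_m$ if $m\in M'$. After shrinking $E_m$, the residues $\partial_mb$ of the classes $b\in\cA$ are characters of the group $\Gamma_m$ of a connected abelian \'etale cover $E'_m\to E_m$. Let $K_m$ be the algebraic closure of $k_m$ in $k(E'_m)$, and let $L_m$ be its Galois closure over $k_m$. If $m\in M'$, then $L_m=K_m$ and $\Gal(L_m/k_m)$ is a quotient of $\Gamma_m$.

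Let $V^0\subset V$ be the open set of sections whose divisor is reduced and contained in $C^0$. The universal divisor $\mathcal D\to V^0$ is finite \'etale. The Weil restriction
\[
\widetilde Y=R_{\mathcal D/V^0}(X\times_C\mathcal D)
\]
is smooth over $V^0$ with geometrically integral fibres. Its points are the pairs $(P,z)$ with $z$ effective and $\pi_*z=\operatorname{div}P$. It is a $\mathbb G_{\rm m}$-torsor over a dense open subset of $Y_\cL$, so $\Br_{\rm nr}(\widetilde Y)=\Br_{\rm nr}(Y_\cL)$.

By corestriction, a class $b\in\Br(\pi^{-1}C^0)$ gives a class $b^{(d)}$ on $\widetilde Y$ whose value at $(P,z)$ is $\langle z,b\rangle$. Let $\cB\subset\Br(\widetilde Y)$ be the finite group of classes
\begin{equation}\label{classes}
\beta=b^{(d)}+\sum_{m\in M\cup M'}\cores_{k_m/k}(\chi_m,\psi_m),
\end{equation}
where $b\in\cA$ and $\chi_m$ is a character of $\Gal(L_m/k_m)$.

When $C=\PP^1$, we choose a coordinate $t$ with $\infty\in C^0$. We identify $V$ with the polynomials of degree at most $d$ and take $\psi_m(P)=P(a_m)$, where $a_m=t(m)$.

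\begin{lem}\label{unram}
If $C=\PP^1$, every class in $\cB\cap\Br_{\rm nr}(\widetilde Y)$ equals $c^{(d)}$ for some $c\in\Br(X)\cap(\cA+\pi^*\Br k(t))$.
\end{lem}

\begin{proof}
Write the class $\beta$ as in \eqref{classes} and put $\chi=\sum\cores_{k_m/k}\chi_m$. Multiplying $P$ by an indeterminate $\lambda$ adds $(\chi,\lambda)$ to $\beta$. Since $\beta$ comes from $Y_\cL$, this symbol vanishes over $k(\widetilde Y)(\lambda)$. Taking its residue gives $\chi=0$, because $\widetilde Y$ is geometrically integral.

Put $c=b+\sum\cores_{k_m/k}(\chi_m,a_m-t)\in\Br k(X)$. The product of $a_m-t$ over the roots of $P$ is $P(a_m)$ divided by the leading coefficient of $P$. As $\chi=0$, it follows that $\beta=c^{(d)}$ at the generic point.

Let $K$ be the function field of $\Sym^{d-1}X$. The pull-back of $\beta$ under the addition map $X\times\Sym^{d-1}X\to\Sym^dX$ is $c$ plus a class from $\Br K$. Hence $c$ has no residues on $X_K$. Since $K/k$ is regular, it has none on $X$, and $c\in\Br(X)$.
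\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Move each $z_v$ slightly, so that $\pi_*z_v$ is reduced and contained in $C^0$. In case (a), this is done by moving each point $x$ of $z_v$, repeated according to its multiplicity, separately in $X(k_v(x))$. Small moves do not change the values of finitely many given Brauer classes. Using Lemma \ref{unram} in case (a), we obtain points $(P_v,z_v)\in\widetilde Y(k_v)$ orthogonal to $\cB\cap\Br_{\rm nr}(\widetilde Y)$.

\emph{Models.} Fix a lattice $\cV\subset V$. Enlarge $S$ so that Proposition \ref{split} applies to $(\psi_m,L_m)_{m\in M}$, and so that the data spread out over $O_S$ as follows.
\begin{itemize}
\item[--] The map $\pi$ extends to a morphism $\mathcal X\to\mathcal C$ of smooth projective $O_S$-schemes. The bundle $\cL$ extends to a globally generated bundle whose sections are $\cV\otimes O_S$.
\item[--] The closures $\tilde m$ are disjoint and equal to $\operatorname{Spec}O_{k_m,S}$. The trivializations of $\cL$ extend to them, and the $L_m/k$ are unramified outside $S$.
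\item[--] Over $\mathcal C^0=\mathcal C\setminus\bigcup\tilde m$, the map $\pi$ is smooth and the classes in $\cA$ are defined. Their orders are invertible.
\item[--] Each $E'_m\to E_m$ extends to an \'etale $\Gamma_m$-cover $\cE'_m\to\cE_m$, where $\cE_m$ is open in $\pi^{-1}\tilde m$ and $\pi$ is smooth along $\cE_m$.
\end{itemize}
By the Lang--Weil estimates we may also assume the following, for every finite field $\F$.
\begin{itemize}
\item[($\alpha$)] Every $\F$-point of $\mathcal C^0$ lifts to $\mathcal X$.
\item[($\beta$)] Every $\F$-point of $\operatorname{Spec}O_{K_m,S}$ lifts to $\cE'_m$.
\item[($\gamma$)] Let $m\in M'$. Given an $\F$-point of $\tilde m$, every element of $\Gamma_m$ above its Frobenius in $\Gal(L_m/k_m)$ is the Frobenius of some lift to $\cE_m(\F)$.
\end{itemize}
For ($\gamma$), the estimates are applied to the twists of the cover.

Apply the formal lemma and rename $S'$ as $S$. We now have
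\begin{equation}\label{orth}
\sum_{v\in S}\inv_v\beta(P_v,z_v)=0\qquad(\beta\in\cB).
\end{equation}

\emph{The point $\theta$.} For $m\in M'$, choose distinct places $v_m\notin S$ that split completely in all the fields $L_{m'}$, $m'\in M\cup M'$. Choose a place $u_m$ of $k_m$ above $v_m$. Since $\dim V\ge2$ and $\cL$ is globally generated, there is an integral vector $P_{v_m}$, nonzero modulo $v_m$, with $u_m(\psi_m(P_{v_m}))=1$. We may take all $\psi_{m'}(P_{v_m})$ invertible in $k_{m'}\otimes k_{v_m}$.

The places $v_m$ contribute nothing to \eqref{recip}. By \eqref{orth}, we can therefore apply Proposition \ref{split} to $(\psi_m,L_m)_{m\in M}$ and $S\cup\{v_m\}_{m\in M'}$. The resulting $P$ satisfies (ii) and (iii) at all places outside $S$, including the $v_m$.

Let $\rho:U'\to U$ define $\Hil$. The variety $\{(y,P)\in U'\times V:P(\rho y)=0\}$ is a vector bundle over $U'$, hence integral. It is finite \'etale over a dense open subset of $V$. By avoiding a thin set, we may thus assume that $\theta=\operatorname{div}P$ is a closed point of $\Hil\cap C^0$. Put $F=k(\theta)$.

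\emph{Local points.} For $v\in S$, the implicit function theorem for $\widetilde Y\to V^0$ gives points $x_w\in X_\theta(F_w)$, for $w\mid v$, whose sum $z'_v$ is close to $z_v$. A positive scalar does not affect the classes \eqref{classes} at an archimedean place. Hence \eqref{orth} holds with $(P,z'_v)$ in place of $(P_v,z_v)$.

Let $w$ be a place of $F$ outside $S$, and view $\theta$ as an $O_w$-point of $\mathcal C$. If it reduces into $\mathcal C^0$, then ($\alpha$) and Hensel's lemma give a point $x_w\in X_\theta(F_w)$ at which $\cA$ vanishes.

Otherwise it meets exactly one $\tilde m$, at a place $u$ of $k_m$ and with some multiplicity $n_w$. Every $\xi_w\in\cE_m(\F_w)$ above its reduction lifts to a point $x_w\in X_\theta(F_w)$. By \cite[Cor.~2.4.3]{Har}, up to a universal sign,
\begin{equation}\label{eval}
\inv_wb(x_w)=n_w\,\partial_mb(\Fr_{\xi_w})\qquad(b\in\cA).
\end{equation}
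By (ii), the divisor of $P$ on $\mathcal C$ is the closure of $\theta$. Computing its intersection with $\tilde m$ in two ways gives
\begin{equation}\label{inter}
u(\psi_m(P))=\sum_{w\mapsto u}n_w\,[\F_w:\F_u].
\end{equation}

If $m\in M$, then $u$ splits completely in $L_m$ by (iii). By ($\beta$) we can choose $\xi_w$ in the image of $\cE'_m(\F_w)$, and then \eqref{eval} vanishes.

If $m\in M'$, choose the $\xi_w$ arbitrarily, as ($\gamma$) allows. Put $\sigma_m=\sum_wn_w\Fr_{\xi_w}\in\Gamma_m$, the sum being over the places where $\theta$ meets $\tilde m$. By \eqref{inter}, the image of $\sigma_m$ in $\Gal(L_m/k_m)$ is
\[
\sum_{u\text{ outside }S}u(\psi_m(P))\Fr_u .
\]
This is zero, by Artin reciprocity and by \eqref{orth} for the classes $\cores_{k_m/k}(\chi,\psi_m)$. By \eqref{inter} again, there is a place $w$ mapping to $u_m$ with $n_w=1$. Using ($\gamma$), replace $\xi_w$ there by a point with Frobenius $\Fr_{\xi_w}-\sigma_m$.

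After this change all $\sigma_m$ vanish. For $b\in\cA$, the sum of the $\inv_wb(x_w)$ outside $S$ is then zero by \eqref{eval}. The sum above $S$ is zero by \eqref{orth} for $b^{(d)}$.
\end{proof}

\begin{rem}\label{general}
Proposition \ref{key} does not assume $X_\eta$ rationally connected. Taking $\cA=0$, the conclusions of (1) and (2) hold whenever every fibre has a component of multiplicity one and the rational points of $X_\theta$ are dense in its adelic points for all $\theta\in\Hil$ of degree $d$. In (1), the vertical Brauer group then suffices, by Lemma \ref{unram}. If these fibres satisfy only the Hasse principle, for rational points or for zero-cycles of degree $1$, one still obtains a closed point or a zero-cycle of degree $d$, respectively.
\end{rem}

\section{Salberger's device in bounded degree}\label{device}

We first deduce Proposition \ref{split} from the following theorem, and then prove the theorem. We write $\Nm$ for a relative norm and $K_\R=K\otimes_\Q\R$.

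\begin{thm}\label{primes}
Let $L_i/K_i$, $1\le i\le r$, be extensions of number fields. Let $\phi_i:\Z^D\to O_{K_i}$ be affine maps whose linear parts $\dot\phi_i$ are independent. Let $\Omega\subset\R^D$ be an open cone. Assume:
\begin{enumerate}
\item[(a)] for every prime $p$ there is $u_p\in\Z_p^D$ with $\phi_i(u_p)\in\Nm((O_{L_i}\otimes\Z_p)^\times)$ for all $i$;
\item[(b)] there is $u_\infty\in\Omega$ with $\dot\phi_i(u_\infty)\in\Nm(L_{i,\R}^\times)$ for all $i$.
\end{enumerate}
Then, for arbitrarily large $H$, there are at least $H^{D-1/4}$ points $u\in\Omega\cap\Z^D$ of size at most $H$ such that each $\phi_i(u)$ generates a prime ideal and lies in $\Nm(O_{L_i})$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{split}]
If the family is empty, add a nonzero linear form, with $L_1=k_1=k$. Take $S$ so large that, outside $S$, the $L_i/k$ are unramified, the maps $\psi_i$ and their pairs send $\cV$ onto the corresponding local rings of integers, and the residue fields have more than $1+\sum[k_i:k]$ elements.

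Consider the id\`ele of $k_i$ equal to $\psi_i(P_v)$ above $S$ and to $1$ elsewhere. By \eqref{recip} and class field theory it equals $c_i\Nm(\eta_i)$, with $c_i\in k_i^\times$ and $\eta_i$ an id\`ele of $L_i$. Every ideal class contains infinitely many primes of absolute degree one. After multiplying $\eta_i$ by an element of $L_i^\times$ and adjusting $c_i$, we may assume that the ideal of $\eta_i$ is $\mathfrak Q_i^{-1}$. Here the $\mathfrak Q_i$ are primes of absolute degree one above distinct places $v_i\notin S$. Outside $S$, the divisor of $c_i$ is then the prime $\mathfrak q_i=\Nm\mathfrak Q_i$, which splits completely in $L_i$.

Put $\phi_i=\psi_i/c_i$. For $v\in S$, the element $\phi_i(P_v)$ is a norm, and it is the norm of a unit if $v$ is finite.

For each $v\notin S$ there is an integral $P_v$, nonzero modulo $v$, with all $\phi_i(P_v)$ units. If $v$ is none of the $v_i$, it suffices to avoid at most $\sum[k_i:k]$ proper subspaces modulo $v$. If $v=v_i$, we do the same inside the hyperplane defined by $\mathfrak q_i$, also avoiding $0$. By independence, none of the other subspaces contains that hyperplane. We then choose a lift at which $\psi_i$ has valuation one at $\mathfrak q_i$. Outside $S$, all units are norms of units.

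Impose on $P\in V$ a sufficiently strong congruence to $P_v$ at the finite places of $T=S\cup\{v_i\}$, and integrality outside $T$. By the Chinese remainder theorem, this defines a coset of a $\Z$-lattice of rank $D=\dim_\Q V$. On this coset the $\phi_i$ are integral and satisfy (a). They satisfy (b) for a narrow cone around $(P_v)_{v\mid\infty}$.

A prime outside $S$ that is a norm from the Galois extension $L_i$ splits completely. So the large vectors $P$ given by Theorem \ref{primes} satisfy (i) and (iii).

Suppose that such a $P$ vanishes modulo some $v\notin T$. Then the prime ideal $(\phi_1(P))$ equals $vO_{k_1}$. In the narrow cone its absolute norm is $\gg\|P\|^{[k_1:\Q]}$, so $\#\F_v\gg\|P\|^{[k:\Q]}$. The height of $[P]\in\PP(V)$ is therefore bounded, and $P$ lies on one of finitely many lines. These lines form a thin set. By \eqref{thin}, we can avoid them together with the given thin set.
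\end{proof}

The proof of Theorem \ref{primes} uses the transference method of Green and Tao \cite{GT10}. The idea of composing a nilsequence with a norm form is due to Browning and Matthiesen \cite{BM}. Here we take norms of \emph{primes} of $L_i$, so that the primes of $K_i$ serve as a majorant. Kai's estimate is applied to both fields. The notation of the rest of this section is independent of \S\ref{curve}.

\subsection{Results from additive combinatorics}

We write $\E$ for an average. For $f$ supported in a box of size $O(T)$ in a lattice of rank $n$, the \emph{Gowers $U^s$ norm at scale $T$} is the $2^s$-th root of the usual sum over parallelepipeds divided by $T^{n(s+1)}$. On a finite group one takes the average instead. We always take $s\ge2$. The norm is unchanged on multiplying $f$ by a character. By Fourier expansion, it does not increase on restricting $f$ to a coset of a subgroup of finite index. It increases by at most a bounded factor on multiplying $f$ by $\tau(\cdot/T)$, for a fixed smooth compactly supported $\tau$.

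Let $K$ be a number field, $\kappa_K$ the residue of $\zeta_K$ at $1$, and $\beta_K(p)$ the proportion of units in $O_K/p$. Put $\Lambda_K(x)=\log\#(O_K/\mathfrak p)$ if $(x)$ is a positive power of a nonzero prime $\mathfrak p$, and $\Lambda_K(x)=0$ otherwise.

\smallskip
\textbf{(K)} (Kai \cite[Theorem 2.2]{Kai}.) Fix a norm on $K_\R$. Let $R$ lie between $\exp((\log T)^{1/100})$ and $\exp((\log T)^{1/3})$. Restricted to $\|x\|\le T$, the function
\[
\Lambda_K(x)-\kappa_K^{-1}\prod_{p<R}\beta_K(p)^{-1}1_{(x,p)=1}
\]
has $U^s$ norm $O((\log T)^{-A})$ at scale $T$, for all $s$ and $A$.
\smallskip

The next three statements concern sequences of data, whose index we suppress. In a nilmanifold $G/\Gamma$, the group $G$ is connected and simply connected.

\smallskip
\textbf{(I)} (The inverse theorem of \cite{GTZ}, in the relative form \cite[Theorem 5.1]{DK}.) Let $T'\in[20T,40T]$ be prime, and let $\nu\ge0$ on $\Z/T'$ satisfy $\|\nu-1\|_{U^{2s}}=o(1)$. Let $f$ be a real function on $\{1,\dots,T\}$ with $|f|\le\nu$ and $U^s$ norm $\gg1$. Along a subsequence, there are a fixed nilmanifold $G/\Gamma$, a fixed continuous function $\Phi$ on it, and elements $a,a_0\in G$, such that $|\sum_xf(x)\Phi(a^xa_0\Gamma)|\gg T$. (The function $\Phi$ can be fixed by the Arzel\`a--Ascoli theorem.)

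\smallskip
\textbf{(C)} (The counting lemma \cite[Theorem 2.17]{CFZ}.) Let $V_1,\dots,V_r$ be finite sets. Let $0\le f_j\le\nu_j$ and $0\le\tilde f_j\le1$ be functions on $\prod V_l$ that do not depend on the $j$-th coordinate. Assume the following.
\begin{itemize}
\item[--] Every subproduct of $\prod_j\prod_\omega\nu_j((u_l^{\omega_l})_{l\ne j})$, where $\omega=(\omega_l)_{l\ne j}\in\{0,1\}^{r-1}$, has average $1+o(1)$ over $u^0,u^1\in\prod V_l$.
\item[--] For each $j$ one has $\E\,(f_j-\tilde f_j)\prod_{l\ne j}a_l=o(1)$, uniformly in $\{0,1\}$-valued functions $a_l$ depending on neither the $j$-th nor the $l$-th coordinate.
\end{itemize}
Then $\E\prod f_j=\E\prod\tilde f_j+o(1)$.
\smallskip

Call a sequence of real polynomials of bounded degree \emph{major at scale $T$} if it has the form $a(x)/q+e(x/T)$, where $q\ge1$ is a fixed integer, $a$ has integer coefficients and $e$ has bounded coefficients. Call it \emph{minor} if no subsequence is major. A map $g$ from a lattice to $G$ is \emph{polynomial} if $\log g$ is. Maps of degree at most $c$ are polynomial sequences for the filtration $(G_{\lceil i/c\rceil})_i$ obtained from the lower central series.

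\smallskip
\textbf{(L)} (Leibman's criterion, in the form \cite[Theorem 8.6]{GT12} with equal side lengths.) Let $T\to\infty$ and let $g$ be polynomial of bounded degree. Suppose that $\xi\circ g$ is minor at scale $T$ for every nonzero rational homomorphism $\xi:G\to\R$. Then $g(x)\Gamma$ equidistributes as $x$ runs over $\{1,\dots,T\}^n$.
\smallskip

The hypothesis of (L) is stable under affine substitutions $x\mapsto x_0+qx$ with $x_0=O(T)$ integral and $q$ fixed. So the conclusion holds on any fixed residue class in the $T$-dilate of any fixed cube. It also holds for any lattice commensurable with $\Gamma$.

\subsection{The majorant}

Put $\ft_i=\Tr_{L_i/K_i}O_{L_i}$, and fix an integer $t\ge1$ lying in all these ideals. Let $w\to\infty$ and put
\[
W=t\prod_{p\le w}p .
\]
Let $N$ be a prime that grows sufficiently fast with $w$; in particular $W\le\log N$. The notation $o(1)$ refers to this limit.

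Consider a number field $K$, an ideal $\ft\ni t$, and an element $b\in O_K$ that is prime to $W$ and bounded in terms of $w$. Give $K_\R$ the sup norm of a $\Z$-basis of $\ft$, and let $\square=\{x\in\ft:\|x\|<N/4\}$. Put
\[
\Lambda_{K,b}(x)=\kappa_K\prod_{p\le w}\beta_K(p)\cdot\Lambda_K(b+Wx)\qquad(x\in\ft).
\]
The \emph{majorant} attached to $(K,\ft,b)$ is the function $\nu$ on $\ft/N\ft$ equal to $\Lambda_{K,b}$ on $\square$ and to $1$ elsewhere. A parallelepiped modulo $N$ with vertices in $\square$ lifts to $\ft$. Hence the two definitions of the Gowers norm agree for functions supported in $\square$.

\begin{lem}\label{forms}
Let $\nu_1,\dots,\nu_\ell$ be majorants attached to triples $(K_j,\ft_j,b_j)$, and let $\lambda_j:\Z^E\to\ft_j$ be fixed independent linear maps. Then
\[
\E_{u\in(\Z/N)^E}\prod_j\nu_j(\lambda_ju)=1+o(1).
\]
In particular, every majorant satisfies $\|\nu-1\|_{U^s}=o(1)$ for all $s$.
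\end{lem}

\begin{proof}
We follow the scheme of \cite{TT,Kai}. Put $R=\exp((\log N)^{1/10})$. Define $\nu^\sharp$ like $\nu$, with
\[
\prod_{w<p<R}\beta_K(p)^{-1}1_{(b+Wx,p)=1}
\]
in place of $\Lambda_{K,b}$. Both functions are bounded by $(\log N)^{O(1)}$. Apply (K) with $T=WN/4$ and restrict to $b+W\ft$. The resulting region differs from $b+W\square$ in a proportion $O_w(1/N)$ of its points. Therefore
\[
\|\nu-\nu^\sharp\|_{U^s}\ll_{w,s,A}(\log N)^{-A}.
\]

For arbitrary functions $h_j$, and $s=\max(2,\ell-1)$, one has
\[
\Big|\E_u\prod_jh_j(\lambda_ju)\Big|\le\|h_i\|_{U^s}\prod_{j\ne i}\|h_j\|_\infty .
\]
To see this, replace $u$ by $u+\sum_{j\ne i}u_j$ with $u_j\in\ker\lambda_j$. Then apply Cauchy--Schwarz in each $u_j$, and use that $\lambda_i$ maps $\ker\lambda_j$ onto $\ft_i/N\ft_i$. We may consequently replace each $\nu_j$ by $\nu_j^\sharp$.

Cut $[0,N)^E$ into $O(1)$ convex polytopes $\mathcal K$ on which each $\lambda_ju$ either stays in one translate of $\square$ by $N\ft_j$ or avoids all these translates. Let $J$ be the set of indices of the first kind. On $\mathcal K$ we must sift the values $b_j+W(\lambda_ju-c_j)$, for $j\in J$ and constants $c_j$, by the primes $w<p<R$.

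Modulo such a prime, the events that these values are non-units have probabilities $1-\beta_{K_j}(p)=O(1/p)$. They are pairwise independent, whatever the constants are. By inclusion--exclusion, their union has a probability $\gamma(p)=O(1/p)$ with
\[
1-\gamma(p)=(1+O(p^{-2}))\prod_{j\in J}\beta_{K_j}(p).
\]
For a squarefree product $q\le N$ of such primes, the number of points of $\mathcal K$ lying in the union for every $p\mid q$ is
\[
\operatorname{vol}(\mathcal K)\prod_{p\mid q}\gamma(p)+O(qN^{E-1}).
\]
Apply the fundamental lemma of the sieve \cite[Ch.~6]{FI} with level $N^{1/4}$, noting that $\log N/\log R\to\infty$. The weighted sum over $\mathcal K$ equals $\operatorname{vol}(\mathcal K)+o(N^E)$. Summing over $\mathcal K$ proves the first assertion.

For the second, expand $\|\nu-1\|_{U^s}^{2^s}$. The vertices of a parallelepiped are independent linear functions of its parameters.
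\end{proof}

\subsection{Norms of primes}

By (a), we can choose $u_0\in\Z^D$, of size at most $tW$, congruent to $u_p$ modulo $tW\Z_p$ for all $p\le w$. Put $b_i=\phi_i(u_0)$ and $\lambda_i=t\dot\phi_i$. Then
\begin{equation}\label{Wtrick}
\phi_i(u_0+tWu)=b_i+W\lambda_i(u),\qquad\lambda_i(u)\in\ft_i .
\end{equation}
Rescale $u_\infty$ so that it and all the $\lambda_i(u_\infty)$ have sup norm less than $1/4$.

In this subsection we fix $i$ and drop it from the notation. Put $n=[K:\Q]$ and $h=[L:K]$, and define $Z$ by $(WZ)^h=WN$. Let $\nu$ be the majorant attached to $(K,\ft,b)$.

Let $y\in O_L$ be prime to $W$. The polynomial map $z\mapsto(\Nm(y+Wz)-\Nm y)/W$ on $O_L$ has linear part $\Nm(y)\Tr(z/y)$. Its other coefficients lie in $WO_K$. So all its coefficients lie in $\ft$, and the norm induces a homomorphism
\[
(O_L/W)^\times\to(O_K/W\ft)^\times .
\]
Let $\mathcal Y$ be a set of representatives, of size $O(W)$, for its fibre over $b$. This fibre is nonempty by the choice of $u_0$. Hence
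\begin{equation}\label{many}
\#\mathcal Y\gg W^{n(h-1)}\prod_{p\le w}\beta_L(p)/\beta_K(p).
\end{equation}
For $y\in\mathcal Y$, define $Q_y:O_L\to\ft$ by
\[
Q_y(z)=(\Nm(y+Wz)-b)/W.
\]

\begin{lem}\label{Q}
For any choice of $y=y(w)\in\mathcal Y$, the map $Q=Q_y$ has the following properties.
\begin{enumerate}
\item[(i)] $Q(Zz)/N$ tends to $\Nm(z)$ coefficientwise.
\item[(ii)] For fixed $q$ and large $w$, all fibres of $Q:O_L/q\to\ft/q\ft$ have the same size.
\item[(iii)] If $f$ is minor at scale $N$, then $f\circ Q$ is minor at scale $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) follows from $(WZ)^h=WN$.

For $p\le w$ we have $WO_K\subset p\ft$, and $y$ is a unit at $p$. So $Q$ reduces modulo $p$, coefficientwise, to a surjective affine map. Hensel's lemma and the Chinese remainder theorem give (ii).

For $p>w$, the reduction of $Q$ differs by invertible affine changes from the norm map of \'etale algebras $O_L/p\to O_K/p$. Thus $Q$ is a dominant morphism of affine spaces modulo \emph{every} prime. It follows that a rational polynomial $a'$ has integer coefficients as soon as $a'\circ Q$ does.

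To prove (iii), suppose that along a subsequence $qf\circ Q=a+e(\cdot/Z)$, with $q$ fixed, $a$ integral and $e$ bounded. The pull-backs under $Q$ of the polynomials of degree at most $\deg f$ form a rational subspace. This subspace contains the constants and does not depend on $N$. The integral vector $a$ is at distance $O(1/Z)$ from it. Since $Z$ grows sufficiently fast with $w$, the vector $a$ lies in it. (One growth condition serves for all degrees at most $w$ and all $y\in\mathcal Y$.)

So $a=a'\circ Q$, and $a'$ has integer coefficients. Write $qf=a'+e'(\cdot/N)$. Then $e'(Q(Zz)/N)=e(z)$. Pull-back under $\Nm$ is injective, so (i) shows that $e'$ is bounded. Hence $f$ is major along the subsequence.
\end{proof}

Choose a smooth function $\tau\ge0$ with compact support in $L_\R^\times$. We require it to be positive at a point of norm $\lambda(u_\infty)$, and $\|\Nm z\|<1/4$ on its support. Normalize Lebesgue measures so that $O_L$ and $\ft$ have covolume one. As $\Nm$ is a submersion on $L_\R^\times$, the image of $\tau(z)\,dz$ has a smooth compactly supported density $\rho$, and $\rho(\lambda u_\infty)>0$. For $x\in\ft$ put
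\[
f(x)=\frac{N^n}{Z^{hn}}\ \E_{y\in\mathcal Y}\sum_{z:\,Q_y(z)=x}\tau(z/Z)\,\Lambda_{L,y}(z),
\qquad
\tilde f(x)=\rho(x/N).
\]
Both functions are supported in $\square$ for large $w$.

\begin{lem}\label{uniform}
After multiplying $\tau$ by a small constant, we have $0\le f\le\nu$ and $0\le\tilde f\le1$. Moreover $\|f-\tilde f\|_{U^s}=o(1)$ for every $s$.
\end{lem}

\begin{proof}
We have $N^n/Z^{hn}=W^{n(h-1)}$. By \eqref{many},
\[
f(x)\ll\prod_{p\le w}\beta_K(p)\sum_\alpha\Lambda_L(\alpha),
\]
where $\Nm\alpha=b+Wx$ and $\alpha/(WZ)$ lies in a fixed compact subset of $L_\R^\times$. Each term is at most $h\Lambda_K(b+Wx)$. At most $h$ ideals $(\alpha)$ give a nonzero term. Each has $O(1)$ generators in this region, since their ratios are units in a fixed compact set. So $f\ll\nu$ uniformly in $w$, which gives the first assertion.

\emph{Reduction to nilsequences.} Suppose that $\|f-\tilde f\|_{U^s}\gg1$ along a subsequence. In the chosen basis, the map
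\[
\iota(x)=(N^n+1)/2+\sum_jx_jN^{j-1}
\]
embeds $\square$ in $\{1,\dots,N^n\}$ and preserves parallelepipeds in both directions. Apply (I) to $\iota_*(f-\tilde f)/2$, with majorant $1+\iota_*(\nu-1)/2$. Its hypothesis holds by Lemma \ref{forms}. We obtain $G/\Gamma$, $\Phi$ and a polynomial map $g:\ft\to G$ of bounded degree, such that $N^{-n}\sum_x(f-\tilde f)(x)\Phi(g(x)\Gamma)$ stays away from zero. For a suitable $y=y(w)$ and $Q=Q_y$, the same is then true of the difference between
\begin{align*}
\Sigma_1&=Z^{-hn}\sum_z\tau(z/Z)\Lambda_{L,y}(z)\,\Phi(g(Q(z))\Gamma),\\
\Sigma_2&=N^{-n}\sum_x\rho(x/N)\,\Phi(g(x)\Gamma).
\end{align*}
We show that $\Sigma_1$ and $\Sigma_2$ have the same limit along a further subsequence.

\emph{Removing the primes of $L$.} Apply Lemma \ref{forms} to $(L,O_L,y)$, with a prime modulus comparable to a large fixed multiple of $Z$. The function $\tau(z/Z)(\Lambda_{L,y}(z)-1)$ has all its Gowers norms $o(1)$ at scale $Z$, and the sum of its absolute values is $O(Z^{hn})$.

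For some fixed $e$, the map $z\mapsto g(Q(z))\Gamma$ sends every $e$-dimensional parallelepiped into a fixed compact subset of $(G/\Gamma)^{\{0,1\}^e}$ on which the vertex $0$ is a continuous function of the others. This subset is the Host--Kra cube space of the filtration; see \cite[Ch.~12 and 14]{HK}. We argue as in \cite[\S11]{GT10}. By the Stone--Weierstrass theorem, $\Phi(g(Q(z))\Gamma)$ is approximated, uniformly in $w$, $z$ and $z_1,\dots,z_e$, by a fixed finite sum of products
\[
\prod_{\omega\ne0}\Phi_\omega\Big(g\Big(Q\Big(z+\sum_j\omega_j(z_j-z)\Big)\Big)\Gamma\Big),
\]
with the $\Phi_\omega$ continuous. Average over $\|z_j\|\le Z$ and apply the Gowers--Cauchy--Schwarz inequality. This shows that replacing $\Lambda_{L,y}$ by $1$ changes $\Sigma_1$ by $o(1)$.

\emph{Factorization.} We use the factorization procedure of \cite{GT12}. Suppose that, along a subsequence, $\xi\circ g=a/q+e(\cdot/N)$ is major for some nonzero rational homomorphism $\xi:G\to\R$. Choose a rational vector $A$ of the Lie algebra with $\xi(\exp A)=1$. Then
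\[
\exp(-e(x/N)A)\,g(x)\,\exp(-a(x)A/q)
\]
is polynomial of bounded degree, with values in $\ker\xi$. Repeat this step inside $\ker\xi$. After at most $\dim G$ steps we have, along a subsequence,
\[
g(x)=\varepsilon(x/N)\,g'(x)\,\gamma(x).
\]
Here $\varepsilon$ converges locally uniformly to a continuous map $\varepsilon_\infty$, and $g'$ satisfies the hypothesis of (L) in a connected rational subgroup $G'$. The factor $\gamma(x)$ is a product of fixed rational elements of $G$, raised to powers that are polynomials in $x$ with integer coefficients.

These elements and $\Gamma$ generate a group in which $\Gamma$ has finite index. Hence $\gamma(x)\Gamma$ depends only on the class $c$ of $x$ modulo some fixed integer $q$. Passing to a subsequence, we may write $\gamma(x)\Gamma=\gamma_c\Gamma$ with $\gamma_c$ independent of $w$. Let $\Psi(x,c)$ be the mean of $\Phi(\varepsilon_\infty(x)\,\cdot)$ over the compact orbit $G'\gamma_c\Gamma/\Gamma$.

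\emph{Comparison.} Split $\Sigma_2$ into small cubes and classes modulo $q$. By (L) applied to $g'$,
\[
\Sigma_2\to\E_c\int\rho(x)\Psi(x,c)\,dx.
\]
By Lemma \ref{Q}(iii), (L) also applies to $g'\circ Q$ at scale $Z$. Together with Lemma \ref{Q}(i) and (ii), the same splitting gives
\[
\Sigma_1\to\E_c\int\tau(z)\Psi(\Nm z,c)\,dz.
\]
The two limits agree by the definition of $\rho$. This is the desired contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{primes}}

Regard $f_i$, $\tilde f_i$ and $\nu_i$ as functions on $\ft_i/N\ft_i$. By adding maps to the zero group, with all three functions equal to $1$, we may assume $r\ge3$. Let $V_j$ be the kernel of $\lambda_j$ on $(\Z/N)^D$. The sum map $\prod V_j\to(\Z/N)^D$ is onto. We apply (C) to our functions, evaluated at $\lambda_j(u_1+\dots+u_r)$.

The maps $\lambda_j(\sum_{l\ne j}u_l^{\omega_l})$ in the first hypothesis of (C) are independent. Indeed, given two of them, each involves a variable $u_l^0$ or $u_l^1$ that the other does not, and each is surjective in that variable. So Lemma \ref{forms} gives the first hypothesis. By Cauchy--Schwarz, the average in the second hypothesis is at most $\|f_j-\tilde f_j\|_{U^{r-1}}$ in absolute value. This is $o(1)$ by Lemma \ref{uniform}. We obtain the case $\chi=1$ of
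\begin{equation}\label{count}
\E_u\,\chi(u)\Big(\prod_if_i(\lambda_iu)-\prod_i\tilde f_i(\lambda_iu)\Big)=o(1).
\end{equation}

In fact \eqref{count} holds uniformly for all characters $\chi$ of $(\Z/N)^D$. If $\chi$ is nontrivial on $\bigcap V_i$, the left side is zero. Otherwise $\chi=\prod\chi_i\circ\lambda_i$ for some characters $\chi_i$. Each $\chi_i$ is a bounded linear combination of the four functions $(1\pm\operatorname{Re}\chi_i)/2$ and $(1\pm\operatorname{Im}\chi_i)/2$. Multiplying $f_i$ and $\tilde f_i$ by one of these preserves the conclusions of Lemma \ref{uniform}, so (C) applies again.

Let $\sigma\ge0$ be a smooth function, positive at $u_\infty$ and supported in a small neighbourhood of $u_\infty$ inside $\Omega$. Its Fourier series on $(\R/\Z)^D$ converges absolutely. Also $\lambda_iu\in\square$ whenever $\sigma(u/N)\ne0$. Thus \eqref{count} gives
\[
N^{-D}\sum_{u\in\Z^D}\sigma(u/N)\prod_if_i(\lambda_iu)\longrightarrow\int\sigma(u)\prod_i\rho_i(\lambda_iu)\,du>0 .
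\]
Since $f_i\ll\log N$, there are $\gg N^D(\log N)^{-r}$ nonzero terms.

For each of them, \eqref{Wtrick} shows that $\phi_i(u_0+tWu)$ lies in $\Nm(O_{L_i})$ and generates a prime power. This value lies in the $WN$-dilate of a fixed compact subset of $K_{i,\R}^\times$. With $n=[K_i:\Q]$, that region contains $O((WN)^{n/2})$ generators of higher prime powers. Each is taken at $O(N^{D-n})$ points $u$. These terms are negligible. The remaining points $u_0+tWu$ lie in $\Omega$ and have size at most $H=tWN$. As $W\le\log N$, there are more than $H^{D-1/4}$ of them for large $w$. \qed

\section{The case where the base is $\PP^n$}\label{proj}

We prove part (3) of the Main Theorem by induction on $n$, over all number fields. The reduction by a pencil of hyperplanes is a standard one; compare \cite{Har,Liang}. For $n=1$, apply part (1) to $\{dz_v\}$, noting that $de\ge d_0$.

Let $n\ge2$. Let $D_1,\dots,D_s\subset\PP^n$ be the prime divisors over whose generic points the fibre is not split. Splitness spreads out from the generic point of any subvariety. So there is a closed subset $T$ of codimension at least $2$ such that all fibres outside $T\cup\bigcup D_i$ are split. Let $U'\to U$ define $\Hil$, and let $k'$ be the field of constants of $U'$.

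By Bertini's theorems, the hyperplanes $H$ in a dense open subset of the dual space have the following properties.
\begin{itemize}
\item[--] The map $X_H=\pi^{-1}H\to H$ is a fibration with rationally connected generic fibre.
\item[--] $H$ lies in no $D_i$, and $H\cap T$ has codimension at least $2$ in $H$.
\item[--] The preimage of $H$ in each geometric component of $U'$ is irreducible.
\end{itemize}
For such an $H$, the non-split divisors of $X_H\to H$ are components of the $H\cap D_i$. The degrees of the components of $H\cap D_i$ add up to at most $\deg D_i$. Therefore $\Delta(X_H\to H)\le\Delta(\pi)$.

Choose a general $k$-rational linear subspace $\Pi$ of codimension $2$. Then $\pi^{-1}\Pi$ is smooth and geometrically integral of codimension $2$, and almost all hyperplanes through $\Pi$ have the above properties. Blowing up $\pi^{-1}\Pi$ gives a fibration $X'\to\PP^1$ whose fibres are the $X_H$ with $H\supset\Pi$. Its generic fibre is rationally connected.

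All fibres of $X'\to\PP^1$ are split. Indeed, $X_H$ is smooth along $\pi^{-1}\Pi$, and the component of its smooth locus that contains $\pi^{-1}\Pi$ is geometrically integral.

We have $\Br(X')=\Br(X)$, and this group is finite modulo constants. Move the $z_v$ slightly off $\pi^{-1}\Pi$, keeping their orthogonality, and lift them to $X'$. Apply Proposition \ref{key} to $X'\to\PP^1$ in degree $e$, together with the specialization statement of \S\ref{conv}. We obtain a hyperplane $H$ as above, defined over a field $F$ of degree $e$, and an adelic point $\{x_w\}$ of $X_H$ orthogonal to $\Br(X_H)$. At the given places, $\sum_{w\mid v}x_w$ is close to $z_v$. We may also assume that $F$ is linearly disjoint from $k'$, since this is the Hilbertian condition defined by $\PP^1_{k'}\to\PP^1_k$.

The restriction of $U'\to U$ to $(H\cap U)\setminus\Pi$ is now integral. It defines a generalized Hilbertian subset of $H\cong\PP^{n-1}_F$. Since $H\setminus\Pi$ is a closed fibre of $\PP^n\setminus\Pi\to\PP^1$, the points of this subset of degree $d$ over $F$ are points of $\Hil$ of degree $de$ over $k$. So $X_H\to H$ satisfies $(F_d)$ over $F$.

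By induction, with $e=1$, the family $\{dx_w\}$ is approximated by a closed point of $X_H$ of degree $d$ over $F$. For a close enough approximation, this point lies outside $\pi^{-1}\Pi$. It is then a closed point of $X$ of degree $de$ approximating $\{dz_v\}$. \qed

\section{Normic bundles and bundles of Ch\^atelet surfaces}\label{examples}

Hypothesis $(F_d)$ holds for all $d$, over a dense open subset, when the generic fibre is birational to a homogeneous space of a connected linear group with connected geometric stabilizers \cite{Bor}. This includes torsors under tori. It also holds for Ch\^atelet surfaces \cite{CTSSD}. In these cases the Main Theorem is unconditional. We record two families.

\begin{prop}
Let $f\in k[t]$ be a nonzero polynomial whose irreducible factors have degree at most $\delta\ge1$. Consider one of the equations
\[
\Nm_{K/k}(\mathbf x)=f(t),\qquad\qquad y^2-az^2=f(t)h(x),
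\]
where $K/k$ is any finite extension, $a\in k^\times$, and $h$ is a separable quartic. Let $X$ be a smooth projective compactification of the locus $f(t)\ne0$ to which $t$ extends as a morphism to $\PP^1$.

For every $d\ge2\delta-1$, the variety $X$ satisfies $(W_d)$, and every smooth projective model of $\Sym^dX$ satisfies $(W_1)$. If the Brauer--Manin set of $X$ is nonempty, then $X$ has a closed point of every degree $d\ge2\delta-1$.
\end{prop}

\begin{proof}
The non-split fibres of $X\to\PP^1$ lie over the zeros of $f$ and over $\infty$, so $\Delta\le2\delta$. Part (1) gives $(W_d)$. Applying it to $d$ times a point of the Brauer--Manin set gives the last assertion.

A smooth projective model of $\Sym^dX$ is rationally connected, so its Brauer group is finite modulo constants. Any point of its Brauer--Manin set can therefore be moved, within that set, into a dense open subset shared with $Y_{\mathcal O(d)}$. Part (2) then applies.
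\end{proof}

In particular, when the Brauer--Manin set is nonempty, $X$ has a zero-cycle of degree $1$ supported on two points of degree at most $2\delta$, whatever the degrees of $f$ and $K$.

\end{document}
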